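\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ii}{\mathbf i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bA}{\mathbf A}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bT}{\mathbf T}
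\newcommand{\bV}{\mathbf V}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\wn}[2]{\|#1\|_{(#2)}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Multicritical edges of Jack measures and their Laplace transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Jack measure is a law on partitions which depends on a parameter $\beta>0$ and on a real function
on the circle, its symbol. If the maximum of the symbol is degenerate, of order $2m$, then the
longest rows leave the Tracy--Widom class. Their fluctuations have so far been understood only in
the determinantal case $\beta=2$.

For every $\beta>0$ and $m\ge1$ we construct a point process, the Airy$_\beta$ process of order $m$,
and give a convergent series for all joint moments of its Laplace transform. We prove that it is the
limit of the longest rows, on the scale $N^{1/(2m+1)}$, for every analytic symbol with a unique
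maximum of order $2m$. Several maxima of this order produce independent copies of the process.

The proofs expand high powers of a Dunkl operator in infinitely many variables into decorated walks.
The walks have signed weights, and we control them by weighted operator norms.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

The longest rows of a Plancherel random partition fluctuate like the largest eigenvalues of a
complex Gaussian Hermitian matrix \cite{BDJ,BOO,Ok00}. Their common limit, the Airy point process,
has been deformed in two directions.

The first direction changes the inverse temperature $\beta$. For matrices it leads to the
Airy$_\beta$ process \cite{RRV}. For partitions one replaces Schur functions by Jack functions, and
the same process appears \cite{GH,Xu}.

The second direction changes the order of the edge. Le~Doussal, Majumdar and Schehr \cite{LMS} found
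a hierarchy of \emph{multicritical} edges, indexed by $m=1,2,\dots$, at which the density vanishes
with exponent $\frac1{2m}$. Betea, Bouttier and Walsh \cite{BBW} showed that these edges govern
suitably tuned Schur measures; see also \cite{KZ}. The resulting higher-order Tracy--Widom laws solve
the Painlev\'e~II hierarchy \cite{LMS,CCG}. All of this rests on determinantal formulas, and hence
on $\beta=2$.

This leaves the question of whether multicritical edges exist at other temperatures. The prelimit
objects are available, because Jack measures make sense for every $\beta>0$ and can be tuned in the
same way as Schur measures. To our knowledge, no edge limit theorem for them was known when $m\ge2$
and $\beta\neq2$, and no candidate for the limit had been proposed. We answer the question as follows.
\begin{itemize}
\item For each pair $(\beta,m)$ we construct a point process and characterize it by explicit
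formulas for the moments of its Laplace transform (Theorem \ref{thm:main}).
\item We prove that it is the edge limit of every Jack measure whose analytic symbol has a unique
maximum of order $2m$, and we find the limit for several such maxima (Theorem \ref{thm:conv}).
\end{itemize}

\subsection{Jack measures and their symbols}

Fix $\beta>0$ and put $\alpha=2/\beta$. Let $\Lambda=\C[p_1,p_2,\dots]$ be the algebra of symmetric
functions. We use the scalar product in which $\|1\|=1$ and the adjoint of multiplication by $p_j$ is
$p_j^*=\alpha j\,\partial/\partial p_j$. The Jack functions $J_\lambda$, indexed by partitions
$\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$, form an orthogonal basis of $\Lambda$, and they satisfy
the Cauchy identity \cite[Chapter VI.10]{Mac}
\begin{equation}\label{eq:cauchy}
 \sum_\lambda\frac{J_\lambda(p)J_\lambda(p')}{\|J_\lambda\|^2}
 =\exp\Big(\sum_{j\ge1}\frac{p_jp_j'}{\alpha j}\Big).
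\end{equation}

\begin{definition}\label{def:jack}
Let $v_1,v_2,\dots$ be complex numbers which decay exponentially and are not all zero. For $N>0$, the
\emph{Jack measure} with \emph{symbol}
$v(\ph)=\sum_{j\ge1}(v_je^{\ii j\ph}+\bar v_je^{-\ii j\ph})$ is the probability measure
\[
 \PP_N(\lambda)=\exp\Big(-N^2\sum_{j\ge1}\frac{|v_j|^2}{\alpha j}\Big)\,
 \frac{|J_\lambda(Nv)|^2}{\|J_\lambda\|^2},
\]
where $J_\lambda(Nv)$ is the value of $J_\lambda$ at $p_j=Nv_j$.
\end{definition}

Jack measures go back to Kerov \cite{Ker} and to Borodin and Olshanski \cite{BO}. For $\beta=2$ they
are Okounkov's Schur measures \cite{Ok01}. In the generality of Definition \ref{def:jack} they were
studied by Moll \cite{Moll}, who found their limit shapes and global Gaussian fluctuations; see also
\cite{CDM}. The symbol $2\cos\ph$ gives the Poissonized Jack--Plancherel measure.

Let $E=\max v>0$, and let $\ph_1,\dots,\ph_r\in\R/2\pi\Z$ be the points at which the maximum is
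attained. We say that the symbol has an \emph{edge of order $m$} if
\begin{equation}\label{eq:order}
 v(\ph)=E-c_a(\ph-\ph_a)^{2m}+O\big(|\ph-\ph_a|^{2m+1}\big),\qquad c_a>0,\qquad a=1,\dots,r.
\end{equation}
If the maximum is unique, then this holds for some $m$ by analyticity. The simplest example is
\begin{equation}\label{eq:example}
 v(\ph)=\binom{2m}{m}-\Big(2\sin\frac\ph2\Big)^{2m},\qquad v_j=(-1)^{j+1}\binom{2m}{m+j},
\end{equation}
for which $r=1$ and $c_1=1$. If all $v_j$ are nonnegative, then $m=1$. So signs cannot be avoided at
a multicritical edge.

\subsection{Edge limits via higher-order Airy$_\beta$ processes}

\begin{theorem}\label{thm:main}
For every $\beta>0$ and every integer $m\ge1$ there is a random sequence of real numbers
$\cA_1\ge\cA_2\ge\cdots$, unique in law, such that for all $n\ge1$ and $k_1,\dots,k_n>0$
\begin{equation}\label{eq:main}
 \E\Bigg[\prod_{l=1}^n\sum_{i=1}^\infty e^{k_l\cA_i}\Bigg]=\bL_{\beta,m}(k_1,\dots,k_n).
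\end{equation}
The right-hand side is the convergent series of Definition \ref{def:L}.
\end{theorem}

We call $\cA=(\cA_i)_{i\ge1}$ the \emph{Airy$_\beta$ process of order $m$}.

\begin{theorem}\label{thm:conv}
Let $\beta>0$, and let $\lambda$ be distributed according to a Jack measure whose symbol satisfies
\eqref{eq:order}. Take independent Airy$_\beta$ processes $\cA^{(1)},\dots,\cA^{(r)}$ of order $m$,
and list the numbers $c_a^{1/(2m+1)}\cA_i^{(a)}$ in decreasing order as $\xi_1\ge\xi_2\ge\cdots$.
Then, in the sense of finite-dimensional distributions,
\[
 \Bigg(\frac{\frac2\beta\lambda_i-EN}{N^{1/(2m+1)}}\Bigg)_{i\ge1}
 \longrightarrow(\xi_i)_{i\ge1},\qquad N\to\infty .
\]
\end{theorem}

The formulas also give direct information about the limit. Throughout the text we write
\[
 \gamma=\frac{2m+1}{4m}\in\Big(\frac12,\frac34\Big].
\]

\begin{theorem}\label{thm:prop}
The Airy$_\beta$ process of order $m$ has the following properties.
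\begin{enumerate}
\item[(i)] Almost surely, $\#\{i:\cA_i>-R\}\sim R^{2\gamma}/(2\pi\gamma)$ as $R\to\infty$.
\item[(ii)] As $k\to0$,
\[
 \E\sum_ie^{k\cA_i}=\frac{\Gamma(2\gamma)}{\pi k^{2\gamma}}
 +\frac m4\Big(\frac2\beta-1\Big)+O(k^{2\gamma}).
\]
In particular, different pairs $(\beta,m)$ give different laws.
\item[(iii)] There are $C,c>0$ such that $\PP(\cA_1>s)\le C\exp(-cs^{2\gamma})$ for $s\ge1$.
\item[(iv)] Each moment \eqref{eq:main} extends to an entire function of $1/\beta$.
\end{enumerate}
\end{theorem}

For $\beta=2$, comparison with \cite{BBW} shows that $\cA_1$ has the higher-order Tracy--Widom law
of \cite{LMS}. The effect of several maxima at $\beta=2$ was studied by Walsh \cite{Wal}.

For $\beta\ne2$, the closest earlier work is that of Xu \cite{Xu}. It proves convergence of edge
moments, at several times and for all $\beta>0$, for a class of Jack processes with nonnegative power
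sums. For $\beta\ge1$ it identifies the one-time limit with the Airy$_\beta$ process. Regular edges
of related discrete models are treated by loop equations in \cite{GH,HXX}. All these results concern
$m=1$. They show that for $\beta\ge1$ our process of order $1$ is the usual Airy$_\beta$ process, up
to normalization. Our main interest is in $m\ge2$.

\begin{remark}
By Jack duality \cite[Chapter VI.10]{Mac}, transposing $\lambda$ replaces $(\beta,N,v(\ph))$ with
$(4/\beta,\beta N/2,-v(\ph+\pi))$. Thus Theorem \ref{thm:conv} also describes the longest columns,
in terms of the minima of $v$ and the processes with parameter $4/\beta$.
\end{remark}

\begin{remark}
We do not treat symbols whose global maxima have different orders, and we do not obtain a closed
formula for the distribution function of $\cA_1$.
\end{remark}

\subsection{Methodology}

The usual tools for general $\beta$ are tridiagonal models, loop equations, and Markov dynamics. We do
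not know how to apply any of them when $m\ge2$. The weight $|J_\lambda(Nv)|^2$ has no product form,
and the values $J_\lambda(Nv)$ change sign, so the standard growth dynamics have negative rates.

We use instead the idea by which Gorin, Xu and Zhang \cite{GXZ} constructed the Airy$_\beta$ line
ensemble; see also \cite{KX}. One applies a high power of a Dunkl operator to an exponential
generating function. The result is a sum over walks, which record the degree of one marked variable.
The walks carry decorations, at which degree is exchanged with the other variables. If the terms with
many decorations are uniformly small, then the expansion survives the edge limit and gives the moments
of a Laplace transform. Xu \cite{Xu} carried this program over to Jack measures. We take from
\cite{GXZ} the program itself and the use of exponential tails to solve the moment problem. The
removal of spectral weights in Section \ref{sec:weights} has a counterpart in \cite{Xu}. Our Dunkl
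operator is the one of Nazarov and Sklyanin \cite{NS}, whose Wick expansion on Jack measures is due
to Moll \cite{Moll}.

In \cite{GXZ,KX,Xu} the undecorated walk has positive weights, and the estimates come from
conditioned random walks and Brownian excursions. At a multicritical edge the walk has signed steps
and zero variance, and its limit is generated by $-(-\partial^2)^m$. Estimating walks one at a time
would destroy the cancellations which create the edge.

We therefore never separate the walks. The undecorated walk is a Toeplitz operator. All decorations
together form one operator, which preserves the total degree and is bounded by it. In norms with an
exponential weight on the degree, a term with $D$ decorations costs $(CD)^D$, and the ordering of the
decorations in time pays for this. The ingredients of this estimate are classical: Ovsyannikov's
scales of spaces \cite{Ovs}, Davies' exponential weights \cite{Dav}, and an extrapolation argument in
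the style of Coulhon \cite{Cou}. Each end of a walk contributes a singularity $s^{-\gamma}$ in time.
Since $\gamma<1$, no principal values are needed.

\medskip
\noindent\textbf{Notations.} We set $\eps=N^{-1/(2m+1)}$ and $\R_+=(0,\infty)$. Scalar products are
linear in the second argument. The constants $C,c>0$ depend only on $\beta$ and on the symbol, unless
stated otherwise, and may change from line to line.

\section{Formulas for joint moments}\label{sec:formulas}

\subsection{The boundary kernel}

Let $\bT=-(-\partial_y^2)^m$ act in $L^2(\R_+)$ with the Dirichlet conditions
$f(0)=\dots=f^{(m-1)}(0)=0$. This operator is self-adjoint and nonpositive. For $s>0$ define
$\psi_s\in L^2(\R_+)$ by
\[
 \langle\psi_s,f\rangle=(e^{s\bT}f)^{(m)}(0).
\]
For $m=1$ this is the density of the first passage of a Brownian motion to $0$.

Let $\bA(z)$ be the monic polynomial of degree $m$, with all roots in $\Re z<0$, such that
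$\bA(z)\bA(-z)=1+(-z^2)^m$. Let $\chi\in L^2(\R_+)$ be the function with Laplace transform $1/\bA$.
It solves $\chi+(-\partial^2)^m\chi=0$, its derivatives of order less than $m-1$ vanish at $0$, and
$\chi^{(m-1)}(0)=1$. Integration by parts gives $\langle\chi,(1-\bT)f\rangle=f^{(m)}(0)$ for $f$ in
the domain of $\bT$. This identity and a dilation give, respectively,
\begin{equation}\label{eq:psi}
 \psi_s=(1-\bT)e^{s\bT}\chi,\qquad \psi_s(y)=s^{-\frac{m+1}{2m}}\,\psi_1\big(s^{-\frac1{2m}}y\big).
\end{equation}
Put $\bZ_0(k)=\|\psi_{k/2}\|^2$. By \eqref{eq:psi} this is a multiple of $k^{-2\gamma}$, and
\[
 \int_0^\infty ke^{-k}\bZ_0(k)\,\dd k=\|\chi\|^2=\frac1{2\pi}\int_\R\frac{\dd\theta}{1+\theta^{2m}}
 =\frac{\Gamma(2\gamma)\Gamma(2-2\gamma)}{\pi}.
\]
Therefore
\begin{equation}\label{eq:Z0}
 \bZ_0(k)=\frac{\Gamma(2\gamma)}{\pi k^{2\gamma}} .
\end{equation}

\subsection{Decorations}

Let $\cF=\bigoplus_{q\ge0}L^2_{\rm sym}(\R_+^q)$ be the symmetric Fock space, with vacuum vector
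$\Omega$. An element of $\cF\otimes L^2(\R_+)$ is a sequence of functions
$f^{(q)}(y;\eta_1,\dots,\eta_q)$ which are symmetric in the $\eta_i$. We call $y$ the \emph{height}
and the $\eta_i$ the \emph{stored parts}. The operator $\bT$ acts on the height. We view $\psi_s$ also
as the map $f\mapsto f\otimes\psi_s$ from $\cF$ to $\cF\otimes L^2(\R_+)$, with adjoint $\psi_s^*$.
The decoration operator $\bV$ is given by
\begin{align}
 (\bV f)^{(q)}(y;\eta_1,\dots,\eta_q)
 ={}&(\alpha-1)\,y\,f^{(q)}(y;\eta_1,\dots,\eta_q)\notag\\
 &+\frac1{\sqrt q}\sum_{i=1}^q\sqrt{\alpha\eta_i}\,
   f^{(q-1)}(y+\eta_i;\eta_1,\dots,\widehat{\eta_i},\dots,\eta_q)\label{eq:V}\\
 &+\sqrt{q+1}\int_0^y\sqrt{\alpha\eta}\,f^{(q+1)}(y-\eta;\eta,\eta_1,\dots,\eta_q)\,\dd\eta .\notag
\end{align}
The second line is absent for $q=0$. The operator $\bV$ preserves the total degree
$\bH=y+\sum_i\eta_i$.

\begin{definition}\label{def:L}
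For $d\ge1$ and $k>0$, let
\begin{equation}\label{eq:Zd}
 \bZ_d(k)=\int_{\substack{s_0,\dots,s_d>0\\ s_0+\dots+s_d=k}}
 \psi_{s_d}^*\,\bV e^{s_{d-1}\bT}\,\bV\cdots e^{s_1\bT}\,\bV\,\psi_{s_0}\;\dd s_1\cdots\dd s_d ,
\end{equation}
with $d$ factors $\bV$. With $\bZ_0(k)$ as in \eqref{eq:Z0}, we set
\[
 \bL_{\beta,m}(k_1,\dots,k_n)=\sum_{d_1,\dots,d_n\ge0}
 \big\langle\Omega,\,\bZ_{d_n}(k_n)\cdots\bZ_{d_1}(k_1)\,\Omega\big\rangle .
\]
\end{definition}

The time integrals are taken after the pairing with $\Omega$. In Section \ref{sec:limit} we show that
the integrands are well defined, and that the integrals and the series converge absolutely.

Each factor $\bZ_d(k)$ describes an excursion of duration $k$ above $0$, with $d$ decorations. A
decoration may keep the height $y$, with weight $(\alpha-1)y$. It may also lower the height by some
$\eta$ and store this amount, or raise the height by an amount stored earlier, possibly during another
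excursion. Each matched pair of jumps has weight $\alpha\eta\,\dd\eta$.

\begin{example}
Take $m=n=1$ and $\beta=2$, so that $\chi(y)=e^{-y}$. The term $d=1$ vanishes. The term $d=2$ is a
multiple of $k^{3/2}$, and its integral against $e^{-k}\dd k$ is
$\langle\chi,(1-\bT)^{-1}\chi\rangle\int_0^\infty\eta e^{-2\eta}\dd\eta=\frac1{32}$. Hence the series
begins with $\frac1{2\sqrt\pi}k^{-3/2}+\frac1{24\sqrt\pi}k^{3/2}$. This agrees with the known value
$e^{k^3/12}/(2\sqrt\pi k^{3/2})$ for the Airy process.
\end{example}

\section{Joint moments through Dunkl operators}\label{sec:dunkl}

\subsection{The Dunkl operator in infinitely many variables}

Let $\delta_0,\delta_1,\dots$ be the standard basis of $\ell^2=\ell^2(\Z_{\ge0})$, and put
$Y\delta_h=h\delta_h$ and $S\delta_h=\delta_{h+1}$. Let $\cH$ be the Hilbert space completion of
$\Lambda\otimes\ell^2$. Write $\iota f=f\otimes\delta_0$ for $f\in\Lambda$, and let $\cN$ be the
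degree operator on $\Lambda$. Define
\begin{equation}\label{eq:L}
 L=(\alpha-1)Y+\sum_{j\ge1}\big(S^jp_j^*+S^{*j}p_j\big).
\end{equation}
This operator is symmetric and preserves the total degree $Y+\cN$. If $\delta_h$ is read as the $h$th
power of a marked variable, then $L$ is a version of the trigonometric Dunkl operator of that
variable, in the presence of infinitely many others \cite{NS,SV}.

For a partition $\lambda$ with $\ell$ nonzero rows, put $X_i=\alpha\lambda_i-i+1$ for $i\ge1$, and
\begin{equation}\label{eq:G}
 G_\lambda(u)=\frac1{u+\ell}\prod_{i=1}^\ell\frac{u-X_i+1}{u-X_i}=\int\frac{\fm_\lambda(\dd x)}{u-x}.
\end{equation}
Since $X_i-X_{i+1}\ge1$, the zeros and poles interlace. So $\fm_\lambda$ is a probability measure on
$[-\ell,\alpha\lambda_1]$, namely Kerov's transition measure \cite{Ker}. Expanding at $u=\infty$
shows that its mean is $0$. We use the following eigenrelation.

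\begin{theorem}[Nazarov--Sklyanin \cite{NS}; see \cite{Moll,MM} for this form]\label{thm:NS}
For every partition $\lambda$ and every integer $b\ge0$,
\[
 \iota^*L^b\iota\,J_\lambda=\Big(\int x^b\,\fm_\lambda(\dd x)\Big)J_\lambda .
\]
\end{theorem}

\begin{lemma}\label{lem:degree}
We have $\|Lf\|\le(|\alpha-1|+2\sqrt\alpha)\,\|(Y+\cN)f\|$.
\end{lemma}

\begin{proof}
We may assume that $f=\sum_hf_h\otimes\delta_h$ is homogeneous of total degree $M$. Let
$B=\sum_jS^jp_j^*$. The $h$th component of $Bf$ is $\sum_{j=1}^hp_j^*f_{h-j}$, which has at most $M$
terms. By the Cauchy--Schwarz inequality and the identity $\sum_jp_jp_j^*=\alpha\cN$,
\[
 \|Bf\|^2\le M\sum_h\sum_j\|p_j^*f_h\|^2\le\alpha M^2\|f\|^2 .
\]
On the subspace of degree $M$, the adjoint $B^*$ has the same norm as $B$, and $\|Y\|\le M$.
\end{proof}

\subsection{Action on the generating function}

Let $T=\sum_j(v_jS^j+\bar v_jS^{*j})$ be the Toeplitz operator on $\ell^2$ with symbol $v$.

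\begin{prop}\label{prop:moments}
For all integers $b_1,\dots,b_n\ge0$,
\begin{equation}\label{eq:moments}
 \E\prod_{l=1}^n\int x^{b_l}\,\fm_\lambda(\dd x)
 =\Big\langle1,\ \iota^*(NT+L)^{b_n}\iota\cdots\iota^*(NT+L)^{b_1}\iota\ 1\Big\rangle .
\end{equation}
\end{prop}

\begin{proof}
Let $\Upsilon=\exp\big(\sum_jNv_jp_j/(\alpha j)\big)$. By \eqref{eq:cauchy}, the squared norm of the
projection of $\Upsilon/\|\Upsilon\|$ on $J_\lambda$ is $\PP_N(\lambda)$. The size $|\lambda|$ has a
compound Poisson law with exponentially decaying jumps, so all its moments are finite. By Theorem
\ref{thm:NS}, the left-hand side of \eqref{eq:moments} equals
\[
 \|\Upsilon\|^{-2}\big\langle\Upsilon,\ \iota^*L^{b_n}\iota\cdots\iota^*L^{b_1}\iota\ \Upsilon\big\rangle .
\]
Since $p_j^*\Upsilon=Nv_j\Upsilon$, every noncommutative polynomial $Q$ satisfies
\begin{equation}\label{eq:shift}
 \|\Upsilon\|^{-2}\langle\Upsilon,Q(p,p^*)\Upsilon\rangle
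 =\langle1,Q(p+N\bar v,\,p^*+Nv)\,1\rangle .
\end{equation}
Indeed, this is clear if all the $p_j^*$ stand to the right of all the $p_j$, and the shift preserves
the commutation relations. The shift turns $L$ into $NT+L$.

To be exact, we apply \eqref{eq:shift} to the compression of $L$ to heights $h\le M$, whose entries
involve finitely many $p_j$ and $p_j^*$. We then let $M\to\infty$ on both sides. This is allowed
because the compressions of $L$ satisfy Lemma \ref{lem:degree}, and the compressions of $T$ are
uniformly bounded in each of the norms $\|(1+Y+\cN)^bf\|$.
\end{proof}

\section{Scaling limit of general moments}\label{sec:limit}

\subsection{Asymptotic statement}

For $u\ge E$ let
\begin{equation}\label{eq:g}
 g(u)=\exp\Big(-\frac1{2\pi}\int_0^{2\pi}\log\big(u-v(\ph)\big)\,\dd\ph\Big),\qquad
 g_*=g(E)\in(0,\infty).
\end{equation}
Let $\nu_N$ be $N/g_*$ times the image of $\fm_\lambda$ under $x\mapsto\eps(x-EN)$, and put
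\[
 Z_N(k)=\int e^{kx}\,\nu_N(\dd x),\qquad \kappa_a=c_a^{1/(2m+1)} .
\]

\begin{theorem}\label{thm:moments}
Assume \eqref{eq:order}. Let $k_1,\dots,k_n>0$ and $K=k_1+\dots+k_n$. If $K\le c/\eps$, then
\begin{equation}\label{eq:apriori}
 \E\prod_{l=1}^nZ_N(k_l)\le C^n\,e^{CK^{2m+1}}\prod_{l=1}^nk_l^{-2\gamma}.
\end{equation}
Moreover, for fixed $k_1,\dots,k_n$,
\begin{equation}\label{eq:limit}
 \lim_{N\to\infty}\E\prod_{l=1}^nZ_N(k_l)
 =\sum_{a_1,\dots,a_n=1}^r\ \prod_{a=1}^r\bL_{\beta,m}\big((\kappa_ak_l)_{l:\,a_l=a}\big),
\end{equation}
where $\bL_{\beta,m}$ of the empty list is $1$.
\end{theorem}

The proof has three steps. We expand the moments by the number of decorations, bound the terms
uniformly in $N$, and find the limit of each term. The facts which involve only the Toeplitz operator
are proved in Appendix \ref{app}.

\subsection{Setup and discrete expansion}

Since $\eps N=\eps^{-2m}$, we have $\eps(NT+L-EN)=T_N+V_N$, where
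\[
 T_N=\eps^{-2m}(T-E)\le0,\qquad V_N=\eps L .
\]
We also set
\[
 \psi^N_s=(N/g_*)^{1/2}\,e^{sT_N}\delta_0,\qquad H=\eps(Y+\cN),\qquad \wn f\rho=\|e^{\rho H}f\| .
\]
The weighted norms are used on $\cH$ and on both of its tensor factors.

\begin{lemma}\label{lem:norms}
There is $\rho_0>0$ such that, for $0\le\rho\le\rho_0/\eps$ and $s>0$:
\begin{enumerate}
\item[(a)] $\wn{V_Nf}{\rho-\delta}\le C\delta^{-1}\wn f\rho$ for $0<\delta\le\rho$;
\item[(b)] $\wn{Tf}\rho\le C\wn f\rho$ and $\wn{e^{sT_N}f}\rho\le e^{Cs\rho^{2m}}\wn f\rho$;
\item[(c)] $\wn{\psi_s^N}\rho\le Cs^{-\gamma}e^{Cs\rho^{2m}}$.
\end{enumerate}
\end{lemma}

Part (a) follows from Lemma \ref{lem:degree}, because $V_N$ commutes with $H$ and
$He^{-\delta H}\le\delta^{-1}$. Parts (b) and (c) are proved in Section \ref{app:bounds}.

Define $Z^N_d(k)$ for $d\ge1$ by \eqref{eq:Zd}, with $(\bT,\bV,\psi_s)$ replaced by
$(T_N,V_N,\psi_s^N)$. Let $Z_0^N(k)=\|\psi^N_{k/2}\|^2$.

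\begin{lemma}\label{lem:expansion}
If $K\le c/\eps$, then
\begin{equation}\label{eq:expansion}
 \E\prod_{l=1}^nZ_N(k_l)=\sum_{d_1,\dots,d_n\ge0}
 \big\langle1,\,Z^N_{d_n}(k_n)\cdots Z^N_{d_1}(k_1)\,1\big\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Consider a word of length $b$ in the letters $NT$ and $L$, with any number of projections
$\iota\iota^*$ inserted, and apply it to $\iota1$. Start with the weight $\rho=\rho_0/\eps$ and lower
it by $\rho/b$ at each letter $L$. By Lemma \ref{lem:norms}(a),(b), the resulting vector has norm at
most $(C(b+N))^b\le C^be^{b+N}b!$.

Now multiply \eqref{eq:moments} by $\prod_l(\eps k_l)^{b_l}/b_l!$ and sum over the $b_l$. If $\eps K$
is small, the right-hand side converges absolutely, even after it is expanded into words. Taking only
even $b_l$ shows that $\E\prod_l\int\cosh(\eps k_lx)\,\fm_\lambda(\dd x)<\infty$. So the left-hand
side sums to $\E\prod_l\int e^{\eps k_lx}\,\fm_\lambda(\dd x)$.

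Absolute convergence allows us to group the words by the number of letters $L$ in each factor. For a
single factor, this grouping is the identity of power series in noncommuting letters
\[
 e^{t(P+Q)}=\sum_{d\ge0}\int_{s_0+\dots+s_d=t}e^{s_dP}Qe^{s_{d-1}P}\cdots Qe^{s_0P}\,
 \dd s_1\cdots\dd s_d .
\]
Multiplying by $(N/g_*)^ne^{-\eps KEN}$ gives \eqref{eq:expansion}.
\end{proof}

\subsection{A general bound on decorated walks}

\begin{prop}\label{prop:bound}
There is a constant $C_1$ such that, for all $D\ge0$ and $0<\rho\le\rho_0/\eps$,
\begin{equation}\label{eq:bound}
 \sum_{d_1+\dots+d_n=D}\Big|\big\langle1,\,Z^N_{d_n}(k_n)\cdots Z^N_{d_1}(k_1)\,1\big\rangle\Big|
 \le C_1^n\Big(\frac{C_1K}\rho\Big)^De^{C_1K\rho^{2m}}\prod_{l=1}^nk_l^{-2\gamma}.
\end{equation}
The bound remains true if the absolute values are placed inside the time integrals.
\end{prop}

\begin{proof}
Fix the $d_l$ and the times $s_{l,0},\dots,s_{l,d_l}$ in the $l$th factor. Read the product from right
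to left. Start with the weight $\rho$, and lower it by $\rho/D$ at each of the $D$ factors $V_N$. Each
of these factors costs $CD/\rho$. For every weight $\rho'\ge0$ we have
\[
 \wn{f\otimes\psi^N_s}{\rho'}=\wn f{\rho'}\wn{\psi^N_s}{\rho'},\qquad
 \wn{(\psi^N_s)^*f}{\rho'}\le\|\psi^N_s\|\,\wn f{\rho'} .
\]
Hence Lemma \ref{lem:norms} bounds the integrand by
\begin{equation}\label{eq:dominant}
 C^n\Big(\frac{CD}\rho\Big)^De^{CK\rho^{2m}}
 \prod_{l:\,d_l=0}k_l^{-2\gamma}\prod_{l:\,d_l\ge1}\big(s_{l,0}\,s_{l,d_l}\big)^{-\gamma}.
\end{equation}
Since $\gamma<1$, Dirichlet's integral gives, for $d\ge1$,
\[
 \int_{s_0+\dots+s_d=k}(s_0s_d)^{-\gamma}\,\dd s_1\cdots\dd s_d
 =\frac{\Gamma(1-\gamma)^2}{\Gamma(d+1-2\gamma)}\,k^{d-2\gamma}\le\frac{(Ck)^d}{d!}\,k^{-2\gamma}.
\]
Finally, $\sum_{d_1+\dots+d_n=D}\prod_lk_l^{d_l}/d_l!=K^D/D!$ and $D^D/D!\le e^D$.
\end{proof}

Taking $\rho=2C_1K$ and summing over $D$ proves \eqref{eq:apriori}. It also shows that, for fixed
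$k_1,\dots,k_n$, the series \eqref{eq:expansion} converges uniformly in large $N$.

\subsection{Limits of the individual terms}

Each maximum of the symbol contributes its own copy of $L^2(\R_+)$, which we call a \emph{channel}.
For $f=(f_1,\dots,f_r)\in L^2(\R_+;\C^r)$ define $I_Nf\in\ell^2$ by
\[
 (I_Nf)_h=\eps^{-1/2}\sum_{a=1}^re^{-\ii h\ph_a}\int_{\eps h}^{\eps(h+1)}f_a(y)\,\dd y .
\]
Then $\|I_N\|\le\sqrt r$, and $\langle I_Nf,I_Nf'\rangle\to\langle f,f'\rangle$ for all $f,f'$. For
smooth compactly supported functions this follows by summation by parts, since the $\ph_a$ are
distinct, and the general case follows by density.

The completion of $\Lambda$ is the symmetric Fock space over $\ell^2(\Z_{\ge1})$, in which $p_j$ is
$\sqrt{\alpha j}$ times the $j$th creation operator. In these coordinates $L$ is given by
\eqref{eq:V}, with integer variables and with a sum in place of the integral. We apply $I_N$ to the
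height and to every stored part, discarding the index $0$ for the stored parts. This defines $I_N$ on
the vectors with boundedly many stored parts in
\[
 \cF^{\otimes r}\qquad\text{and in}\qquad\cF^{\otimes r}\otimes L^2(\R_+;\C^r),
\]
where we identify $\cF^{\otimes r}$ with the Fock space over $L^2(\R_+;\C^r)$. Only such vectors occur
in a given term of \eqref{eq:expansion}. We write
\[
 f_N\rightsquigarrow f\qquad\text{if}\qquad\|f_N-I_Nf\|\to0 .
\]
This convergence preserves scalar products and tensor products.

\begin{lemma}\label{lem:toeplitz}
Every sequence $N\to\infty$ has a subsequence along which the following holds, for some numbers
$\omega_1,\dots,\omega_r$ of modulus one and for all $s>0$. If $f_N\in\ell^2$ and
$f_N\rightsquigarrow f$, then
\[
 e^{sT_N}f_N\rightsquigarrow\big(e^{sc_a\bT}f_a\big)_{a=1}^r .
\]
Moreover, $\psi^N_s\rightsquigarrow\big(\omega_a\sqrt{c_a}\,\psi_{c_as}\big)_{a=1}^r$.
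\end{lemma}

This is proved in Section \ref{app:limit}. Next, let $\bV^{\oplus}$ be the operator which preserves
the channel of the height, and which in channel $a$ acts as $\bV$ on the height and the $a$th copy of
$\cF$.

\begin{lemma}\label{lem:Vlimit}
Suppose that the $f_N\in\cH$ have boundedly many stored parts, $f_N\rightsquigarrow f$, and
$\limsup_N\wn{f_N}2<\infty$. Then $V_Nf_N\rightsquigarrow\bV^\oplus f$.
\end{lemma}

\begin{proof}
First let $f$ be smooth, with compact support in the open orthants, and let $f_N=I_Nf$. Consider the
three lines of the discrete version of \eqref{eq:V}. The powers of $\eps$ match in each of them, and
the first line converges directly.

In the second line, the height $h+j$ in channel $a$ carries the phase
$e^{-\ii h\ph_a}e^{-\ii j\ph_a}$. So the new stored part $j$ is created in channel $a$.

In the third line, the height $h-j$ in channel $a$ and the stored part $j$ in channel $a'$ carry the
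phase $e^{-\ii h\ph_a}e^{\ii j(\ph_a-\ph_{a'})}$. For $a'=a$, the sum over $j$ is a Riemann sum for the
integral in \eqref{eq:V}. For $a'\ne a$ it tends to zero, by summation by parts. Both statements are
uniform in the remaining variables, which range over a bounded set after rescaling.

This proves the lemma for such $f$. Passing to the limit in Lemma \ref{lem:degree}, we get
$\|\bV^\oplus f\|\le C\|\bH f\|$, and this bound extends by density.

Now consider general $f_N$. For each $R$ we have
$\min(e^{2H},R)f_N\rightsquigarrow\min(e^{2\bH},R)f$, so that $\|e^{2\bH}f\|<\infty$. Given
$\delta\in(0,1)$, choose $f'$ as in the first paragraph with $\|e^{2\bH}(f-f')\|\le\delta$. Then
\[
 \limsup_N\|f_N-I_Nf'\|\le\delta,\qquad\limsup_N\wn{f_N-I_Nf'}2\le C',
\]
with $C'$ independent of $\delta$. The Cauchy--Schwarz inequality gives
$\limsup_N\wn{f_N-I_Nf'}1\le\sqrt{C'\delta}$. By Lemma \ref{lem:norms}(a), the vector
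$V_N(f_N-I_Nf')$ has norm $O(\sqrt\delta)$ for large $N$. Also $\|\bV^\oplus(f-f')\|\le C\delta$. It
remains to let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Only \eqref{eq:limit} remains to be proved, and we may pass to a subsequence as in Lemma
\ref{lem:toeplitz}. Fix the $d_l$ and all the times in a term of \eqref{eq:expansion}, and apply the
operators one at a time, from right to left. By Lemma \ref{lem:norms}, all the intermediate vectors
are bounded in every fixed weighted norm as $N\to\infty$. Lemma \ref{lem:Vlimit} handles the factors
$V_N$. Lemma \ref{lem:toeplitz} handles the factors $e^{sT_N}$, $\psi^N_s$ and $(\psi_s^N)^*$: these
are uniformly bounded and act only on the height, so it is enough to test them on tensor products.

Thus the integrands converge. By \eqref{eq:dominant} and dominated convergence, so do the integrals,
and by Proposition \ref{prop:bound} so does the series.

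The limiting operators preserve the channel of the height. Therefore each $Z_d^N(k)$ is replaced by a
sum over $a$ of operators acting on the $a$th copy of $\cF$. The $a$th of them is \eqref{eq:Zd}, with
$\bT$ replaced by $c_a\bT$ and $\psi_s$ replaced by $\sqrt{c_a}\,\psi_{c_as}$; the phase $\omega_a$
cancels. Apply the unitary dilation of all variables by $\kappa_a$. It fixes $\Omega$ and, by
\eqref{eq:psi}, turns
\[
 c_a\bT,\quad\bV,\quad\sqrt{c_a}\,\psi_{c_as}\qquad\text{into}\qquad
 \kappa_a\bT,\quad\kappa_a\bV,\quad\psi_{\kappa_as}.
\]
So the $a$th operator becomes $\bZ_d(\kappa_ak)$. The vacuum expectation factorizes over the $r$
copies of $\cF$, which gives \eqref{eq:limit}.
\end{proof}

Apply this argument to the symbol \eqref{eq:example}. It shows that the terms in Definition
\ref{def:L} are well defined, and that they satisfy \eqref{eq:bound} for \emph{every} $\rho>0$.

\section{Random process convergence}\label{sec:process}

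\subsection{Uniqueness and convergence of the weighted measures}

\begin{lemma}\label{lem:unique}
Let $\nu$ be a random measure on $\R$, and let $Z(k)=\int e^{kx}\nu(\dd x)$. Suppose that the moments
$\E\prod_lZ(k_l)$ satisfy the bound \eqref{eq:apriori} for all $k_1,\dots,k_n>0$. Then they determine
the law of $\nu$.
\end{lemma}

\begin{proof}
These moments are the Laplace transforms of the measures $\E\nu^{\otimes n}$. Hence they determine
the joint moments of the variables $\nu(B)$, for bounded Borel sets $B$. Take
$k=n^{-2m/(2m+1)}\le1$, so that $k^{-2\gamma}=(nk)^{2m+1}=n$. Then for $R>0$
\[
 \E\,\nu([-R,\infty))^n\le e^{nR}\,\E Z(k)^n\le(Ce^Rn)^n .
\]
So each $\nu(B)$ has a finite exponential moment, and the joint moments determine the joint laws.
\end{proof}

By \eqref{eq:apriori} with $n=1$ and $k=1/R$, we have for large $N$
\begin{equation}\label{eq:mass}
 \E\,\nu_N([-R,\infty))\le CR^{2\gamma},\qquad R\ge1 .
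\end{equation}
Thus the $\nu_N$ are tight in the vague topology. Moreover,
\[
 \int_{|x|>R}e^{kx}\,\nu_N(\dd x)\le e^{-kR/2}Z_N(k/2)+e^{-kR}Z_N(2k).
\]
So along any convergent subsequence, the $Z_N(k)$ converge jointly with $\nu_N$ to the Laplace
transforms of the limit. Their products are uniformly integrable by \eqref{eq:apriori}. Theorem
\ref{thm:moments} and Lemma \ref{lem:unique} now give the following.

\begin{prop}\label{prop:nu}
The measures $\nu_N$ converge in law to a random measure $\nu$. It is the unique random measure for
which $\E\prod_l\int e^{k_lx}\nu(\dd x)$ is given by the right-hand side of \eqref{eq:limit}.
\end{prop}

\subsection{Removal of the weights}\label{sec:weights}

The atoms of $\nu_N$ lie among the points $x_i=\eps(X_i-EN)$, but their masses are random. We now show
that these masses can be replaced by $1$.

\begin{prop}\label{prop:weights}
The counting measures $\sum_{i\ge1}\delta_{x_i}$ converge in law to $\nu$ in the vague topology.
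Moreover, $\lim_{s\to\infty}\limsup_{N\to\infty}\PP(x_1>s)=0$.
\end{prop}

\begin{proof}
\emph{Step 1: the value of the Stieltjes transform at the edge.} Fix $u$ with $\Im u>0$. Let
$\bar\fm$ be the image of $\fm_\lambda$ under $x\mapsto x/N$, and put
\begin{equation}\label{eq:calG}
 \mathcal G_N(u)=\frac N{g_*}\,G_\lambda\big(EN+u/\eps\big)
 =\eps\int\frac{\nu_N(\dd x)}{u-x}=\frac1{g_*}\int\frac{\bar\fm(\dd t)}{E+\eps^{2m}u-t}.
\end{equation}
We claim that $\mathcal G_N(u)\to1$ in probability.

Let $\mu$ be the spectral measure of $T$ at $\delta_0$. Divide \eqref{eq:moments} by $N^{\sum_l b_l}$.
The words containing $L$ contribute $O(1/N)$, so the joint moments of the variables
$\int t^b\,\dd\bar\fm$ converge to the products of the moments of $\mu$. Since $\mu$ has compact
support, $\bar\fm\to\mu$ weakly in probability. By \eqref{eq:szego} below and monotone convergence,
$\int(E-t)^{-1}\mu(\dd t)=g_*$.

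Split the last integral in \eqref{eq:calG} at $t=E-\delta$, where $E-\delta$ is not an atom of $\mu$.
The part $t\le E-\delta$ converges in probability to a number which tends to $1$ as $\delta\to0$. By
\eqref{eq:mass}, the expected modulus of the other part is at most
\[
 \eps\,\E\int_{x>-\delta\eps^{-2m}}\frac{\nu_N(\dd x)}{|u-x|}
 \le C_u\,\eps\Big(1+(\delta\eps^{-2m})^{2\gamma-1}\Big)=C_u\big(\eps+\delta^{1/(2m)}\big).
\]
This proves the claim.

\smallskip
\emph{Step 2: comparison of Poisson integrals.} For a measure $\sigma$ write
$P\sigma(u)=\int\frac{\Im u}{|u-x|^2}\,\sigma(\dd x)$. Let $\tilde\nu_N$ be the sum, over $i\ge1$, of
the uniform probability measures on the intervals $[x_i-\eps,x_i]$.

In \eqref{eq:G}, the logarithm of the $i$th ratio is $\int_{X_i-1}^{X_i}\frac{\dd x}{u-x}$. The
intervals $[X_i-1,X_i]$ with $i>\ell$ fill the half-line $(-\infty,-\ell]$, and they account for the
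argument of the prefactor. Hence
\[
 -\arg\mathcal G_N(u)=\eps\,P\tilde\nu_N(u),\qquad\text{while}\qquad
 -\Im\mathcal G_N(u)=\eps\,P\nu_N(u).
\]
By Step 1, the ratio $P\tilde\nu_N(u)/P\nu_N(u)$ tends to $1$ in probability.

Since $2\gamma<2$, the bounds \eqref{eq:mass} and $\E Z_N(1)\le C$ show that the region $|x|>R$
contributes $o(1)$ to $\E\,P\nu_N(u)$ as $R\to\infty$, uniformly in $N$. Therefore the $P\nu_N(u)$,
and hence the $P\tilde\nu_N(u)$, converge in law to $P\nu(u)$, jointly over a countable dense set of
points $u$.

For positive measures, convergence of the Poisson integrals on such a set implies vague convergence.
So $\tilde\nu_N\to\nu$ in law, by Skorokhod's representation theorem. Moving masses by at most $\eps$
does not change the limit. This proves the first statement.

\smallskip
\emph{Step 3: the first row.} Let $\lambda^-=(\lambda_2,\lambda_3,\dots)$. By \eqref{eq:G},
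\[
 G_\lambda(u)=\frac{u-X_1+1}{u-X_1}\,G_{\lambda^-}(u+1).
\]
The measure $\fm_{\lambda^-}$ has mean $0$ and is supported to the left of $X_1+1$. By Jensen's
inequality,
\[
 \fm_\lambda(\{X_1\})=G_{\lambda^-}(X_1+1)\ge\frac1{X_1+1}.
\]
If $x_1\ge0$, then $X_1+1\le CN(1+x_1)$, and so $Z_N(1)\ge c\,e^{x_1}/(1+x_1)$. Markov's inequality
gives $\PP(x_1>s)\le C(1+s)e^{-s}$ for $s>0$ and large $N$.
\end{proof}

\subsection{Distributional convergence and properties of the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the symbol \eqref{eq:example}, and let $\nu$ be the limit in Proposition \ref{prop:nu}. Its
Laplace transform $Z(k)$ has the moments $\bL_{\beta,m}$. By Proposition \ref{prop:weights}, $\nu$ is
a vague limit of counting measures, so it is a counting measure. It is finite on every half-line
$[-R,\infty)$, because $Z(1)<\infty$.

It remains to see that $\nu$ has infinitely many points. Apply \eqref{eq:bound} to the terms of
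$\bL_{\beta,m}(k,\dots,k)$, with $\rho=k^{-1/(2m)}$. For fixed $n$ and small $k$, we find that
\begin{equation}\label{eq:smallk}
 \text{the terms with at least $D$ decorations sum to }O\big(k^{2\gamma(D-n)}\big).
\end{equation}
Taking $D=1$ and $n=1,2$, we get
\begin{equation}\label{eq:variance}
 \E\big(Z(k)/\bZ_0(k)-1\big)^2=O(k^{2\gamma}).
\end{equation}
So $Z(k)\to\infty$ in probability as $k\to0$, and $\nu(\R)=\infty$ almost surely. We let
$\cA_1\ge\cA_2\ge\cdots$ be the points of $\nu$. Uniqueness follows from Lemma \ref{lem:unique}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
The right-hand side of \eqref{eq:limit} is the joint moment of the Laplace transforms of
$\sum_i\delta_{\xi_i}$. By Proposition \ref{prop:nu}, this measure has the law of $\nu$.

By Proposition \ref{prop:weights}, the measures $\sum_i\delta_{x_i}$ converge to it vaguely, and no
point escapes to $+\infty$. The limit has infinitely many points, with finitely many in each half-line
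$[-R,\infty)$. Hence the ordered points converge in the sense of finite-dimensional distributions.
Finally, $x_i$ differs from $\eps(\alpha\lambda_i-EN)$ by $\eps(i-1)$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prop}]
(i) Since $2\gamma>1$, the bound \eqref{eq:variance} is summable over $k=1,\frac12,\frac13,\dots$. So
$Z(k)/\bZ_0(k)\to1$ almost surely along this sequence. The finitely many positive points contribute
$O(1)$ to $Z(k)$, and the rest of the sum is monotone in $k$. Hence the limit holds as $k\to0$. Now
apply Karamata's Tauberian theorem and \eqref{eq:Z0}.

(ii) By \eqref{eq:smallk}, the terms with $d\ge2$ sum to $O(k^{2\gamma})$. The term with $d=1$ is
\[
 (\alpha-1)\int_0^k\langle\psi_{k-s},\,y\,\psi_s\rangle\,\dd s ,
\]
and by \eqref{eq:psi} it does not depend on $k$. Integrate it against $e^{-k}\dd k$, and use
$\int_0^\infty e^{-s}\psi_s\,\dd s=\chi$. By Plancherel's theorem, the term is $\alpha-1$ times
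\[
 \int_0^\infty y\,\chi(y)^2\,\dd y
 =\frac1{2\pi}\int_\R\Re\frac{\bA'(\ii\theta)}{\bA(\ii\theta)}\,\frac{\dd\theta}{1+\theta^{2m}} .
\]
The roots of $\bA$ lie on the unit circle. Therefore the measure $\Re(\bA'/\bA)(\ii\theta)\,\dd\theta$,
whose total mass is $m\pi$, is invariant under $\theta\mapsto1/\theta$. This map exchanges
$(1+\theta^{2m})^{-1}$ and $1-(1+\theta^{2m})^{-1}$. So the last display equals $m/4$.

(iii) By \eqref{eq:apriori}, $\PP(\cA_1>s)\le e^{-ks}\,\E Z(k)\le Ck^{-2\gamma}e^{-ks+Ck^{2m+1}}$.
Take $k=cs^{1/(2m)}$ with $c$ small.

(iv) A nonzero vacuum expectation uses the second and third lines of \eqref{eq:V} equally often. So
each term of Definition \ref{def:L} is a polynomial in $\alpha$. The proof of Lemma \ref{lem:degree}
bounds the three lines separately. Hence the proofs of Proposition \ref{prop:bound} and Lemma
\ref{lem:Vlimit} apply to complex $\alpha$, and \eqref{eq:bound} holds for the limiting terms with
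$C_1$ depending only on $m$ and on a bound for $|\alpha|$. Since $\rho$ is arbitrary, the series
converges locally uniformly in $\alpha\in\C$.
\end{proof}

\appendix

\section{Quantitative approximation of signed walks}\label{app}

We identify $\ell^2$ with the Hardy space of the disc by $f\mapsto\sum_hf_hw^h$, and we write
$\mathsf T(\sigma)$ for the Toeplitz operator with symbol $\sigma$. For $|w'|<1$ let
$e_{w'}(w)=(1-\bar w'w)^{-1}$, so that $\langle e_{w'},f\rangle=f(w')$ and $e_0=\delta_0$.

We use the Wiener--Hopf inversion of Toeplitz operators \cite{CSW}. Let $\sigma$ be positive and
analytic on the circle, and let $A$ be the outer function with $|A|^2=\sigma$ and $A(0)>0$. Then
$\mathsf T(\sigma)=\mathsf T(\bar A)\mathsf T(A)$ and $\mathsf T(\bar A)e_{w'}=\overline{A(w')}\,e_{w'}$.
Therefore
\begin{equation}\label{eq:WH}
 \mathsf T(\sigma)^{-1}e_{w'}=\frac{e_{w'}}{\overline{A(w')}\,A}.
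\end{equation}
Take $\sigma=u-v$ and $w'=0$. We get Szeg\H{o}'s formula for the spectral measure $\mu$ of $T$ at
$\delta_0$:
\begin{equation}\label{eq:szego}
 \int\frac{\mu(\dd t)}{u-t}=g(u),\qquad u>E .
\end{equation}

\subsection{Upper bounds}\label{app:bounds}

\begin{proof}[Proof of Lemma \ref{lem:norms}(b)]
Put $\eta=\eps\rho$. The operator $e^{\rho H}Te^{-\rho H}$ is the Toeplitz operator with symbol
$v(\ph-\ii\eta)$. It is uniformly bounded if $\rho_0$ is small. We claim that, for small $\rho_0$,
\begin{equation}\label{eq:strip}
 \Re v(\ph-\ii\eta)\le E+C\eta^{2m},\qquad\ph\in\R,\quad0\le\eta\le\rho_0 .
\end{equation}
Away from the maxima this follows by continuity. Near $\ph_a$, write
$E-v(\ph)=(\ph-\ph_a)^{2m}h_a(\ph)$, where $h_a$ is analytic and $h_a(\ph_a)>0$. If
$\eta\le c|\ph-\ph_a|$ with $c$ small, then $E-v(\ph-\ii\eta)$ has nonnegative real part. Otherwise
its modulus is at most $C\eta^{2m}$. This proves \eqref{eq:strip}.

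Consequently $\Re\langle f,e^{\rho H}T_Ne^{-\rho H}f\rangle\le C\rho^{2m}\|f\|^2$, which gives the
bound on the semigroup.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:norms}(c)]
We start with $\rho=0$. By \eqref{eq:szego}, \eqref{eq:g} and \eqref{eq:order}, for every $\delta>0$,
\[
 \mu([E-\delta,E])\le4\delta^2|g'(E+\delta)|
 \le\frac{4\delta^2g_*}{2\pi}\int_0^{2\pi}\frac{\dd\ph}{E+\delta-v(\ph)}\le C\delta^{2\gamma}.
\]
Since $N=(\eps^{2m})^{-2\gamma}$, it follows that
\begin{equation}\label{eq:unweighted}
 \|\psi_s^N\|^2=\frac N{g_*}\int e^{2s\eps^{-2m}(t-E)}\,\mu(\dd t)\le Cs^{-2\gamma}.
\end{equation}

Let $s_*=(\eps/\rho_0)^{2m}$. The vector $\delta_0$ has norm $1$ for every weight, so part (b) gives
$\wn{\psi_s^N}\rho\le CN^{1/2}e^{Cs\rho^{2m}}$. For $s\le4^ms_*$ we have $N^{1/2}\le Cs^{-\gamma}$.
This proves (c) for such $s$.

For $s\ge s_*$ define $W(s)=s^\gamma\wn{\psi^N_s}{s^{-1/(2m)}}$. We have just seen that $W\le C$ on
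$[s_*,4^ms_*]$. Let $s\ge4^ms_*$, and put $s'=4^{-m}s$ and $\rho=s^{-1/(2m)}$, so that
$(s')^{-1/(2m)}=2\rho$. Part (b), the Cauchy--Schwarz inequality and \eqref{eq:unweighted} give
\[
 \wn{\psi_s^N}\rho\le C\wn{\psi_{s'}^N}\rho
 \le C\,\|\psi^N_{s'}\|^{1/2}\,\wn{\psi^N_{s'}}{2\rho}^{1/2}\le Cs^{-\gamma}\,W(s')^{1/2}.
\]
Thus $W(s)\le C\,W(4^{-m}s)^{1/2}$. By induction, $W$ is bounded on $[s_*,\infty)$, uniformly in $N$.
This proves (c) for $\rho\le s^{-1/(2m)}$.

Finally, suppose that $\rho>s^{-1/(2m)}$. Then $s'=\rho^{-2m}$ lies in $[s_*,s)$, and part (b) gives
\[
 \wn{\psi_s^N}\rho\le e^{Cs\rho^{2m}}\,W(s')\,(s')^{-\gamma}
 \le Cs^{-\gamma}\,(s\rho^{2m})^\gamma\,e^{Cs\rho^{2m}} .
\]
The factor $(s\rho^{2m})^\gamma$ is absorbed into the exponential.
\end{proof}

\subsection{Exact asymptotics}\label{app:limit}

That Toeplitz operators near an extremum of order $2m$ are governed by the Dirichlet problem for
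$(-\partial^2)^m$ is a classical phenomenon \cite{Par}. We need it together with the behavior of the
vector $\delta_0$, so we give a direct proof.

\begin{proof}[Proof of Lemma \ref{lem:toeplitz}]
The operator $1-T_N$ is Toeplitz, with symbol $\sigma_N=1+\eps^{-2m}(E-v)$. Let $A_N$ be the
corresponding outer function, so that $|A_N|\ge1$. Put $\bA_a(z)=\bA(c_a^{1/(2m)}z)$, and for
$\Re z>0$ let $w_{a,z}=e^{\ii\ph_a-\eps z}$.

\smallskip
\emph{Step 1: the outer function.} We have
\[
 \sigma_N(\ph_a+\eps\theta)\to1+c_a\theta^{2m}=|\bA_a(\ii\theta)|^2,\qquad
 1\le\sigma_N(\ph_a+\eps\theta)\le1+C\theta^{2m}.
\]
Write $\log|A_N(w_{a,z})|$ as a Poisson integral and substitute $\ph=\ph_a+\eps\theta$. The rescaled
Poisson kernel is at most $C_z/(1+\theta^2)$. By dominated convergence,
$|A_N(w_{a,z})|\to|\bA_a(z)|$. By Montel's theorem there is a subsequence along which
\[
 \frac1{A_N(w_{a,z})}\to\frac{\omega_a}{\bA_a(z)},\qquad\Re z>0,
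\]
for some constants $\omega_a$ of modulus one.

For real $z>0$, the vectors $\sqrt\eps\,e_{w_{a,z}}$ converge, in the sense of $\rightsquigarrow$, to
the function $e^{-zy}$ in channel $a$. These functions span a dense subspace of $L^2(\R_+;\C^r)$. So
we have the following criterion. Suppose that $\|f_N\|\to\|f\|$, and that
$\sqrt\eps\,f_N(w_{a,z})$ converges to the Laplace transform of $f_a$ at $z$, for all $a$ and $z>0$.
Then $f_N\rightsquigarrow f$.

\smallskip
\emph{Step 2: the resolvent.} Fix $a$ and $z>0$. Let $f=(1-c_a\bT)^{-1}e^{-zy}$, placed in channel
$a$. Its Laplace transform is
\begin{equation}\label{eq:contres}
 z'\mapsto\frac1{(z+z')\,\bA_a(z)\,\bA_a(z')}.
\end{equation}
Indeed, the function with this transform satisfies the $m$ Dirichlet conditions, because
\eqref{eq:contres} decays like $(z')^{-m-1}$. It also satisfies the equation, because
$1+c_a(-\partial^2)^m=\bA_a(-\partial)\bA_a(\partial)$.

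Let $f_N=(1-T_N)^{-1}\sqrt\eps\,e_{w_{a,z}}$. By \eqref{eq:WH},
\[
 \sqrt\eps\,f_N(w_{a',z'})
 =\frac{\eps}{(1-\bar w_{a,z}w_{a',z'})\,\overline{A_N(w_{a,z})}\,A_N(w_{a',z'})} .
\]
This tends to \eqref{eq:contres} if $a'=a$, and to $0$ otherwise. By dominated convergence and
Plancherel's theorem,
\[
 \|f_N\|^2=\frac{\eps}{2\pi|A_N(w_{a,z})|^2}\int_0^{2\pi}
 \frac{|e_{w_{a,z}}(e^{\ii\ph})|^2}{\sigma_N(\ph)}\,\dd\ph
 \longrightarrow\frac1{2\pi\bA_a(z)^2}\int_\R\frac{\dd\theta}{(z^2+\theta^2)(1+c_a\theta^{2m})}
 =\|f\|^2 .
\]
Hence $f_N\rightsquigarrow f$.

The resolvents are contractions. So, by density, $(1-T_N)^{-1}$ maps every $\rightsquigarrow$-convergent
sequence to a convergent one, and it acts on the limits as $\bigoplus_a(1-c_a\bT)^{-1}$. By the
Weierstrass theorem, the corresponding statement holds for $F((1-T_N)^{-1})$ whenever $F$ is
continuous on $[0,1]$. This includes the operators $e^{sT_N}$ and $(1-T_N)e^{sT_N}$.

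\smallskip
\emph{Step 3: the boundary vector.} Let $\chi_N=(N/g_*)^{1/2}(1-T_N)^{-1}\delta_0$. We have
$A_N(0)^{-2}=\eps^{2m}g(E+\eps^{2m})$, and $g(E+\eps^{2m})\to g_*$. So \eqref{eq:WH} gives
\[
 \chi_N=(1+o(1))\,\frac{\eps^{-1/2}}{A_N},
\]
where $o(1)$ is a scalar. Therefore $\sqrt\eps\,\chi_N(w_{a,z})\to\omega_a/\bA_a(z)$, and by
\eqref{eq:order}
\[
 \|\chi_N\|^2=\frac{1+o(1)}{2\pi\eps}\int_0^{2\pi}\frac{\dd\ph}{\sigma_N(\ph)}
 \longrightarrow\sum_{a=1}^r\frac1{2\pi}\int_\R\frac{\dd\theta}{1+c_a\theta^{2m}} .
\]
Hence $\chi_N\rightsquigarrow(\omega_a\chi_a)_{a=1}^r$, where $\chi_a$ has Laplace transform
$1/\bA_a$.

Since $\chi_a^{(m-1)}(0)=c_a^{-1/2}$, the integration by parts which led to \eqref{eq:psi} gives
$\langle\chi_a,(1-c_a\bT)f\rangle=\sqrt{c_a}\,f^{(m)}(0)$. Thus
$(1-c_a\bT)e^{sc_a\bT}\chi_a=\sqrt{c_a}\,\psi_{c_as}$. On the other hand,
$\psi_s^N=(1-T_N)e^{sT_N}\chi_N$. Step 2 now completes the proof.
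\end{proof}

\end{document}
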